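# Classical pretzel knots are independent in concordance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all topological concordance relations among the oriented pretzel knots $P(p_1,p_2,p_3)$ with odd parameters. After the ribbon knots, the knots with trivial Alexander polynomial and one amphichiral family are set aside, the only relations are $K\mathbin\#-K=0$. This remains true when disks in rational homology balls are allowed. We deduce which of these knots are rationally slice and which of Trotter's non-invertible knots are concordant to their reverses. We also prove the slice–ribbon conjecture for connected sums of those with nontrivial Alexander polynomial. The obstruction is a Fox–Milnor condition on a two-variable polynomial of the Seifert surface.

## 1. Introduction

For odd integers $p_1,p_2,p_3$, let $F$ be the surface formed by joining two disks with three bands, the $i$th having $p_i$ signed half-twists. Fix an orientation of the upper disk once and for all. We call the oriented knot $\partial F=P(p_1,p_2,p_3)$ a *classical pretzel knot*. Cyclic permutations of the parameters preserve it, and its reversed mirror is
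$$-P(p_1,p_2,p_3)=P(-p_3,-p_2,-p_1).$$
The family contains all genus one two-bridge knots, and in particular the twist knots.

A knot is *slice* if it bounds a locally flat disk in the four-ball. It is *rationally slice* if it bounds one in some rational homology four-ball. Thus
$$\text{ribbon}\Longrightarrow\text{smoothly slice}\Longrightarrow\text{slice}\Longrightarrow\text{rationally slice}.$$
Write $\mathcal C$ and $\mathcal C_{\mathbb Q}$ for the concordance groups defined by the last two notions.

We use $\doteq$ for equality up to units. A classical pretzel knot has Alexander polynomial
$$\Delta(t)\doteq nt^2+(1-2n)t+n,\qquad n=\frac{p_1p_2+p_2p_3+p_3p_1+1}{4}.$$
If $n=0$, the knot is slice by Freedman's theorem [FQ90].

In the smooth category, Greene and Jabuka [GJ11] found the concordance order of each classical pretzel knot, and Lisca [Lis07] found the relations among two-bridge knots. In the topological category, Casson and Gordon [CG86] determined the slice twist knots. Miller [Mil17] proved that every slice classical pretzel knot with $n\ne0$ is ribbon. Linear independence is known for various infinite subfamilies [Kim05, Dav12, Mil17], and Davis [Dav12] points out that it is open even for the full set of twist knots. Lee [Lee25] determined the smoothly rationally slice genus one two-bridge knots. He also decided topological rational sliceness for all but seven twist knots.

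We settle the independence problem for the whole family, in $\mathcal C_{\mathbb Q}$ as well as in $\mathcal C$.

**Theorem 1.1.** *Let $K_1,\dots,K_N$, with $N\ge1$, be classical pretzel knots that are not ribbon and have nontrivial Alexander polynomials. Suppose that $K_i\ne-K_j$ for all $i$ and $j$, including $i=j$. Then $K_1\mathbin\#\cdots\mathbin\#K_N$ is not rationally slice.*

Repeated summands are allowed. The knots excluded by the case $i=j$ are
$$E_a=P(1,2a-1,-2a-1),\qquad a\ge1.$$
Let $\mathcal B$ contain one knot from each pair $\{K,-K\}$ of non-ribbon classical pretzel knots with $n\neq0$ and $K\ne-K$.

**Corollary 1.2.** *The subgroup of $\mathcal C_{\mathbb Q}$ generated by the classical pretzel knots is free abelian with basis $\mathcal B$. The subgroup they generate in $\mathcal C$ is*
$$\bigoplus_{K\in\mathcal B}\mathbb Z\,K\ \oplus\ \bigoplus_{a\ge1}(\mathbb Z/2)\,E_a .$$
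*In particular, concordant classical pretzel knots are either both slice or isotopic as oriented knots.*

**Corollary 1.3.** *A classical pretzel knot is rationally slice if and only if it is ribbon, is some $E_a$, or has trivial Alexander polynomial. It is smoothly rationally slice if and only if it is ribbon or is some $E_a$.*

**Corollary 1.4** (Slice–ribbon for connected sums). *A connected sum of classical pretzel knots with nontrivial Alexander polynomials is slice if and only if it is ribbon.*

Trotter [Tro63] showed that $P(p_1,p_2,p_3)$ differs from its reverse when the $|p_i|$ are distinct and greater than one. Concordance to reverses was studied by Livingston [Liv83] and Naik [Nai96]. For Trotter's knots we obtain a complete answer.

**Corollary 1.5.** *If the $|p_i|$ are distinct and greater than one, then $P(p_1,p_2,p_3)$ is concordant, or rationally concordant, to its reverse if and only if $n=0$.*

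Here is the plan of the proof. Section 2 cuts a rational slice disk exterior along a hypersurface. This gives a parity condition on the factors of a polynomial $\Theta$, the torsion of the complement of $F$. The condition forces the summands to match in pairs. Section 3 computes $\Theta$ and its Newton polygon. Section 4 finds its factors by reducing modulo the edge polynomials. Section 5 recovers the knot from these factors.

The torsion of pretzel surfaces was computed by Friedl, Juhász and Rasmussen [FJR11]. Cha, Friedl and Kim [CFK11] used such torsions modulo norms to study homology cobordism of homology cylinders. The parity argument in Lemma 2.4 follows Fox–Milnor [FM66] and Kawauchi [Kaw78]. Sums of signatures along orbits, as in Lemma 2.3, appear in work of Cooper and of Gilmer and Livingston; see [GL13].

## 2. Connected sums and a Fox–Milnor condition

Let $K$ be a classical pretzel knot with $n\ne0$, given with its parameters. Let $M$ be its zero surgery, let $T\subset M$ be the torus obtained by capping off $F$, and let $X$ be $M$ cut along $T$.

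The rational Alexander module $A=A(K)$ is the first rational homology of the infinite cyclic cover of $M$. It has dimension two, and a lift of $T$ or of $X$ induces an isomorphism onto it. Thus $A$ carries the deck transformation $t$ and the $t$-invariant intersection form $\omega$ of $T$.

Both $\pi_1(F)$ and $\pi_1(S^3\setminus F)$ are free of rank two. Let
$$\Theta(K)\in\mathbb Z[A]$$
be the determinant of the Fox Jacobian of the positive push-off. It is the order of the twisted module $H_1(X,T)$. Its augmentation is $\pm n$, so it is nonzero.

We need a notion of multiplicity in $\mathbb Q[V]$, where $V$ is a rational vector space written multiplicatively. This ring is the union of the Laurent polynomial rings $\mathbb Q[L]$ over the finitely generated subgroups, or *lattices*, $L\subset V$. Call $f$ *symmetric* if $f\doteq\bar f$, where $\bar v=v^{-1}$. A *symbol* is one of the following, taken up to units:

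* a *planar prime*: a symmetric irreducible element of $\mathbb Q[V]$ whose Newton polytope has dimension two;
* a *binomial* $v-1$ with $v\ne1$.

Let $0\ne g\in\mathbb Q[L]$. For a planar prime $s$, let $e_s(g)$ be its multiplicity in $g$. For binomials, consider the product of all cyclotomic factors $\Phi_d(w)$ of $g$, with $w$ primitive in $L$. By Möbius inversion this product is uniquely of the form $\prod_s s^{e_s(g)}$, where $s$ runs over binomials and $e_s(g)\in\mathbb Z$. These exponents are additive under products and do not change when $L$ is enlarged.

Call a symbol in $\mathbb Q[A]$ *admissible* unless it is $v-1$ with $v$ an eigenvector of $t$. Define $\delta(K)$ to be the set of $t$-orbits $O$ of admissible symbols for which
$$\sum_{s\in O}e_s(\Theta(K))\quad\text{is odd.}$$

**Proposition 2.1.** *Let $K_1,\dots,K_N$ be non-ribbon classical pretzel knots with nontrivial Alexander polynomials whose connected sum is rationally slice. If $\delta(K_1)\neq\varnothing$, then for some $j$, possibly $j=1$, there is an isomorphism $h\colon A(K_1)\to A(K_j)$ that commutes with $t$, negates $\omega$, and carries $\delta(K_1)$ onto $\delta(K_j)$.*

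To set up the proof, glue the exterior of the disk to the standard cobordism between the zero surgery on the connected sum and $\bigsqcup M_i$; see [COT04]. The result is a compact oriented four-manifold $W$ with
$$\partial W=\bigsqcup M_i,\qquad b_1(W)=1,\qquad \chi(W)=0.$$
Choose a generator $\gamma$ of $H_1(W)/\mathrm{torsion}$ so that all the meridians map to $t=\gamma^c$ with $c\ge1$. Let $W_\infty$ be the associated infinite cyclic cover, and put $V=H_1(W_\infty;\mathbb Q)$.

Over each $M_i$ lie $c$ components of $\partial W_\infty$, permuted cyclically by $\gamma$. For such a component $\alpha$, write $A_\alpha\cong A(K_i)$ for its first rational homology. Set
$$\Lambda=\ker\Bigl(\bigoplus_\alpha A_\alpha\to V\Bigr).$$

By topological transversality [FQ90], the cover is dual to a bicollared three-manifold $Y\subset W$ whose boundary consists of $c$ parallel copies of each $T_i$. Cut along $Y$ and lift the result to $W_0\subset W_\infty$. Then $\partial W_0$ is obtained by gluing along tori the pieces $Y$ and $\gamma Y$, one copy of each $X_i$, and some products $T_i\times I$.

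**Lemma 2.2.** *(a) The subspace $\Lambda$ is Lagrangian for the sum of the forms $\omega$.*

*(b) Let $V'$ be a $\gamma$-equivariant quotient vector space of $V$, let $Z\subset W_\infty$ be a compact submanifold of codimension zero, and let $L\subset V'$ be a lattice containing the image of $H_1(Z;\mathbb Z)$. Then the intersection form on $H_2(Z;\mathbb Q[L])$ is zero.*

*Proof.* Let $\Gamma$ be the quotient of $\pi_1(W)$ by the kernel of $\pi_1(W_\infty)\to V'$. This group is poly-(torsion-free abelian), so $\mathbb Q\Gamma$ has a skew field of fractions $\mathcal K$. By [COT03, Propositions 2.9 and 2.11], a finite connected complex with $b_1=1$ and a nontrivial map to $\Gamma$ has $H_0=H_1=0$ with coefficients in $\mathcal K$.

This applies to $W$ and to each $M_i$. Duality gives $H_3(W;\mathcal K)=0$, and $\chi(W)=0$ then gives $H_2(W;\mathcal K)=0$. Hence $H_2(W;\mathbb Q\Gamma)$ is torsion, and its $\mathbb Q\Gamma$-valued intersection form vanishes. So all intersection numbers in the $\Gamma$-cover of $W$ vanish. Each component of the $L$-cover of $Z$ embeds in that cover, which proves (b).

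Taking $V'=0$ shows that $H_*(W_\infty;\mathbb Q)$ is finite-dimensional. By Milnor's duality theorem [Mil68], the pair $(W_\infty,\partial W_\infty)$ satisfies three-dimensional Poincaré duality over $\mathbb Q$, with fundamental class $[Y,\partial Y]$. Part (a) follows as it does for a three-manifold with boundary. $\square$

The next lemma is where this section uses the hypothesis that the knots are not ribbon.

**Lemma 2.3.** *Every map $A_\alpha\to V$ is injective.*

*Proof.* Suppose that $\ell=A_\alpha\cap\Lambda$ is nonzero. We may assume that $\alpha$ contains $X_1\subset\partial W_0$. Since $\ell$ is isotropic and $t$-invariant, it is an eigenline. It is spanned by a simple closed curve $J$ on the Seifert surface of $K_1$.

The two push-offs of $J$ are proportional in homology, with ratio different from $1$, so $J$ has self-linking zero. In a basis beginning with $J$, the Seifert matrix is $\left(\begin{smallmatrix}0&k+1\\k&*\end{smallmatrix}\right)$ with $k\ne0,-1$. Then $t$ acts on $A_\alpha/\ell$ by $((k+1)/k)^{\pm1}$. Put $d=|2k+1|$. We claim that the Levine–Tristram signature of $J$ satisfies
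$$\sigma_J(\zeta)=0\quad\text{whenever $\zeta$ has prime-power order dividing $d$.}\tag{1}$$

Let $V'$ be the quotient of $V$ by the images of the $A_\beta$ with $\beta$ not over $M_1$. The subspace $\Lambda$ is isotropic and contains every $\gamma^j\ell$. Therefore $\bigoplus_{0\le j<c}\gamma^j(A_\alpha/\ell)$ injects into $V'$.

Filling both boundary tori of $X_1$ with slope $J$ gives the zero surgery $M_J$, as in the cobordism of [CHL10]. The meridian $\mu$ of $J$ has nonzero image in $A_\alpha/\ell$. Now $k(k+1)$ is prime to $d$, and $(k+1)/k\equiv-1\pmod d$. So there is a character $\chi_0\colon V'\to S^1$ with
$$\chi_0(\gamma^j\mu)\in\{\zeta,\zeta^{-1}\}\qquad\text{for all }j\in\mathbb Z.$$

Let $Z_r=W_0\cup\dots\cup\gamma^{r-1}W_0$. Form $Z_r'$ by attaching copies of $(S^1\times D^2)\times I$ along bicollars of the following tori in $\partial Z_r$:

* every torus of $\gamma^j\partial Y$, $0\le j\le r$, that lies over $M_1$, filled with slope $J$;
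* the other tori of $\partial Y$ and $\gamma^r\partial Y$, filled with any fixed slopes.

The map to $V'$ extends over $Z_r'$. The boundary of $Z_r'$ contains $r$ copies of $M_J$, with meridians $\gamma^j\mu$ for $0\le j<r$. The rest consists of two copies of a fixed Dehn filling $\widehat Y$ of $Y$, copies of $S^1\times S^2$, and components that map trivially to $V'$.

Let $\chi\colon V'\to S^1$ be injective on the image of $H_1(Z_r;\mathbb Z)$. By Lemma 2.2(b), the $\chi$-twisted intersection form of $Z_r$ is zero. Attachments of the first kind do not change twisted homology. Each attachment of the second kind adds at most one dimension to $H_2$. Thus $|\operatorname{sign}_\chi Z_r'|\le2cN$.

The Atiyah–Patodi–Singer invariant [APS75] satisfies
$$\rho(\partial Z_r',\chi)=\operatorname{sign}Z_r'-\operatorname{sign}_\chi Z_r'.$$
This holds for topological four-manifolds, since they become smoothable after connected sum with a simply connected manifold [FQ90].

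The invariant $\rho$ vanishes on $S^1\times S^2$ and on trivial characters. On $M_J$ it is the Levine–Tristram signature, up to a sign convention. On $\widehat Y$ it is bounded, because the characters form a compact space and the eta invariant is locally bounded in families. Consequently
$$\Bigl|\sum_{0\le j<r}\sigma_J\bigl(\chi(\gamma^j\mu)\bigr)-s_r\Bigr|\le C,$$
where $s_r$ is independent of $\chi$, and $C$ is independent of both $\chi$ and $r$.

The permitted characters are dense, and $\sigma_J$ is locally constant at $1$ and at $\zeta^{\pm1}$. Taking $\chi$ first near the trivial character and then near $\chi_0$ gives $r|\sigma_J(\zeta)|\le2C$ for all $r$. This proves (1).

Finally, let $\Sigma$ be the double branched cover of $K_1$, so that $|H_1(\Sigma)|=d^2$. The characters $J\otimes(i/d)$ of $H_1(\Sigma)$ form an isotropic subgroup of order $d$. They are therefore exactly the characters vanishing on a certain metabolizer.

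Let $\psi=J\otimes(i/d)$ have prime-power order. Since $J$ has self-linking zero, Gilmer's genus one formula [Gil83, Theorem 3.5] says that the Casson–Gordon invariant $\tau(K_1,\psi)$ has signature $2\sigma_J(e^{2\pi\sqrt{-1}\,i/d})$. This is zero by (1). The Casson–Gordon inequality [Mil17, Theorem 2.3] then gives
$$|\sigma_1(\Sigma,\psi)|\le\dim H_1^\psi(\Sigma)+1 .$$
Miller proves that an algebraically slice classical pretzel knot with $n\ne0$ is ribbon if this bound holds for all characters of prime-power order vanishing on some metabolizer [Mil17, proof of Theorem 1.5]. Thus $K_1$ is ribbon, a contradiction. $\square$

Let $\Theta_i\in\mathbb Q[V]$ be the image of $\Theta(K_i)$ under the inclusion $X_i\subset\partial W_0$.

**Lemma 2.4.** *Let $O$ be the $\gamma$-orbit of a symbol supported in the image of some $A_\alpha$. Then $\sum_{s\in O}\sum_i e_s(\Theta_i)$ is even.*

*Proof.* Let $L\subset V$ be any lattice containing the image of $H_1(W_0;\mathbb Z)$. Let $R$ be the localization of $\mathbb Q[L]$ at a symmetric irreducible element $f$. It is a discrete valuation ring with involution.

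By Lemma 2.2(b), the image of $H_2(W_0;R)$ in $H_2(W_0,\partial W_0;R)$ is torsion. Hence the sequence of torsion submodules
$$TH_2(W_0,\partial W_0;R)\longrightarrow TH_1(\partial W_0;R)\longrightarrow TH_1(W_0;R)$$
is exact. Poincaré duality makes the two maps dual to each other, so their images have equal length. The middle module therefore has even length.

By Lemma 2.3, each torus in the decomposition of $\partial W_0$ maps onto a subgroup of rank two in $L$. Since $f$ cannot divide both $v-1$ and $w-1$ for independent $v,w$, these tori are $R$-acyclic. Let $D$ be the order of the torsion submodule of $H_1(Y;\mathbb Q[L])$. By flatness, $D$ does not depend on $L$. The Mayer–Vietoris sequence shows that $f$ has even multiplicity in
$$D\cdot\gamma(D)\cdot\Theta_1\cdots\Theta_N .$$
Thus, for every symbol $s$,
$$e_s(D)+e_{\gamma^{-1}s}(D)+\sum_ie_s(\Theta_i)\equiv0\pmod2.\tag{2}$$

Only finitely many $s\in O$ have nonzero exponent in a given polynomial. This is clear for binomials. For planar primes, $O$ is a finite union of $t$-orbits. The polygons in one $t$-orbit are parallel and have the same positive area, so Minkowski sums of arbitrarily many of them cannot fit in a fixed polytope. We may therefore sum (2) over $O$, and the terms involving $D$ cancel. $\square$

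*Proof of Proposition 2.1.* Let $\alpha$ contain $X_1\subset\partial W_0$, and let $\Pi\subset V$ be the image of $A_\alpha$. Suppose that another component $\beta$ has the same image. The resulting isomorphism $A_\alpha\to A_\beta$ commutes with $t$. It negates $\omega$ because $\Lambda$ is isotropic. Three nonzero forms on $\Pi$ cannot be pairwise opposite, so there is at most one such $\beta$.

Let $O$ be a $t$-orbit of admissible symbols in $\mathbb Q[\Pi]$. For $s\in O$, the plane $\Pi$ is the smallest $t$-invariant subspace parallel to the Newton polytope of $s$. Hence $e_{\gamma^ks}(\Theta_i)\neq0$ is possible only when $\gamma^{-k}X_i$ lies in $\alpha$ or $\beta$. We now apply Lemma 2.4.

If $\beta$ does not exist, then $\sum_{s\in O}e_s(\Theta_1)$ is even for every $O$. This contradicts $\delta(K_1)\ne\varnothing$. So $\beta$ exists and lies over some $M_j$. Let $h$ be the composite of $A_\alpha\to A_\beta$ with a power of $\gamma$ taking $\beta$ to the component containing $X_j$.

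If $j\ne1$, the lemma says that $O\in\delta(K_1)$ if and only if $hO\in\delta(K_j)$. If $j=1$, then $h$ is the restriction to $\Pi$ of a power of $\gamma$ that interchanges $\alpha$ and $\beta$. The lemma then says that $\sum_{s\in O\cup hO}e_s(\Theta_1)$ is even. Whether or not $hO=O$, the same equivalence follows. $\square$

Proposition 2.1 reduces Theorem 1.1 to an algebraic statement.

**Theorem 2.5.** *Let $K,K'$ be non-ribbon classical pretzel knots with nontrivial Alexander polynomials. Then $\delta(K)\ne\varnothing$ unless $K$ is a trefoil or the figure-eight knot. If $\delta(K)\neq\varnothing$ and an isomorphism $h\colon A(K)\to A(K')$ commutes with $t$, negates $\omega$, and carries $\delta(K)$ onto $\delta(K')$, then $K'=-K$.*

## 3. The polynomial of the Seifert surface

Write $p_i=2k_i+1$. Let $y_i$ be a loop around the $i$th band, chosen so that
$$\pi_1(S^3\setminus F)=\langle y_1,y_2,y_3\mid y_1y_2y_3=1\rangle.$$
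In the basis of $H_1(F)$ dual to $y_1,y_2$, the Seifert matrix is
$$S=\frac12\begin{pmatrix}p_1+p_3&p_3+1\\p_3-1&p_2+p_3\end{pmatrix},\qquad\det S=n .$$
The two push-offs have matrices $S$ and $S^T$. Fix signs so that $t=S^TS^{-1}$, and put $Q(v)=2n^2\,\omega(v,tv)$. Direct calculation gives
$$\operatorname{tr}t=2-\frac1n,\qquad\omega(y_1,y_2)=\frac1n,\qquad Q(y_1^iy_2^j)=p_2i^2+p_1j^2+p_3(i-j)^2.\tag{3}$$
The form $Q$ is $t$-invariant, and its isotropic lines are the eigenlines of $t$.

**Lemma 3.1.** *Suppose that $h\colon A(K)\to A(K')$ commutes with $t$ and negates $\omega$. Then $n=n'$ and $Q'\circ h=-Q$. If also $h(y_i)=(y'_{\pi(i)})^{\pm1}$ for a permutation $\pi$, then $p'_{\pi(i)}=-p_i$ and $K'=-K$.*

*Proof.* The first assertion follows from (3). Since $Q(y_i)$ is the sum of the two parameters other than $p_i$, we get $p'_{\pi(i)}=-p_i$. The relation $y_1y_2y_3=1$ forces the three exponents $\pm1$ to agree. As $h$ negates $\omega$, the permutation $\pi$ is odd. $\square$

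For $j\in\mathbb Z$, set $[j]_w=(w^j-1)/(w-1)$.

**Proposition 3.2.** *We have*
$$\Theta\doteq[k_1+1]_{y_1}[k_2+1]_{y_2}[k_3+1]_{y_3}-[k_1]_{y_1}[k_2]_{y_2}[k_3]_{y_3}.\tag{4}$$

*Proof.* The push-off of $\pi_1(F)$ is generated by $y_1^{k_1+1}y_2^{-k_2}$ and $y_2^{k_2+1}y_3^{-k_3}$; see [CT63]. Take the Fox derivatives of these two words and of $y_1y_2y_3$. Up to a unit, the determinant of the resulting $3\times3$ matrix is
$$y_1^{k_1}[k_2]_{y_2}[k_3]_{y_3}+[k_1+1]_{y_1}\,y_2^{k_2}[k_3]_{y_3}+[k_1+1]_{y_1}[k_2+1]_{y_2}\,y_3^{k_3}.$$
Since $w^j=[j+1]_w-[j]_w$, this telescopes to (4). $\square$

In particular, $\Theta$ is symmetric. Replacing $K$ by $-K$ negates $\omega$ and $Q$, and leaves $A$, $t$, $\Theta$ and the set $\{y_1,y_2,y_3\}$ unchanged.

For the rest of this section and in Section 4, assume that $n\neq0$ and that every $|p_i|\ge3$. Passing to $-K$ if necessary, we assume that at least two parameters are positive. If one is negative, write
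$$(p_1,p_2,p_3)=(2a+1,\,2b+1,\,-2m-1),\qquad a,b,m\ge1,$$
and put $x=y_1$, $y=y_2$, $z=xy$. Then $n=ab-m(a+b+1)$, and we may take
$$\Theta=[a+1]_x[b+1]_y[m]_z-[a]_x[b]_y[m+1]_z.\tag{5}$$
We distinguish three types:

* **I.** All three parameters are positive.
* **II.** One is negative, and $ab>m(a+b)$.
* **III.** One is negative, $ab\le m(a+b)$, and $m\ge2$.

This leaves $m=1$ with $(a-1)(b-1)\le1$. If $a=1$ or $b=1$, the knot has parameters $3$ and $-3$ and is ribbon. Otherwise it is $P(5,5,-3)$, which we treat separately in Section 5.

The *edge polynomial* of an edge of a Newton polygon is the sum of the terms on that edge. Opposite edges of $\Theta$ have conjugate edge polynomials, so we list one from each pair.

**Lemma 3.3.** *The coefficients of $\Theta$ lie in $\{0,\pm1\}$. Up to units, its edge polynomials are as follows.*

* *Type I: $[k_i+1]_{y_i}$ for $i=1,2,3$.*
* *Type II: $x^a-z^m$ and $y^b-z^m$, and also $[m]_z$ if $m\ge2$.*
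* *Type III: $[m]_z$ and $x^a+y^b$, with the latter replaced by $x^a-z^m+y^b$ if $ab=m(a+b)$.*

*Proof.* In type I, exponent triples giving the same monomial differ by multiples of $(1,1,1)$. Those occurring in the first product of (4) form an interval, and all but the last of them occur in the second product. Thus all coefficients are $0$ or $1$. The polygon of the second product lies in the interior of the polygon of the first, which gives the edges.

For (5), put $\lambda=\max(i-a,j-b)$ and $\kappa=\min(i,j)$. The coefficient of $x^iy^j$ is the number of integers in $[0,m-1]\cap[\lambda,\kappa]$ minus the number in $[0,m]\cap[\lambda+1,\kappa]$. It is therefore
$$\begin{cases}\phantom{-}1&\text{if }0\le\lambda\le\kappa<m,\\-1&\text{if }m\le i<a\text{ and }m\le j<b,\\\phantom{-}0&\text{otherwise.}\end{cases}\tag{6}$$

The positive terms satisfy $-b\le i-j\le a$, and those with $i-j=a$ sum to $x^a[m]_z$. They also satisfy $bi+aj\ge ab$, with equality only for $x^a$ and $y^b$. By symmetry, their convex hull is the parallelogram with vertices $x^a$, $y^b$, $x^az^{m-1}$, $y^bz^{m-1}$.

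The negative terms, if there are any, form a rectangle in the strip $-b<i-j<a$. Its corner $z^m$ lies beyond the line $bi+aj=ab$ exactly in type II. It lies on that line exactly when $ab=m(a+b)$. This settles type III. In type II, the functional $mi+(a-m)j$ is minimized on the support precisely at $x^a$ and $z^m$. The same holds with $x$ and $y$ interchanged. $\square$

## 4. Irreducible factors

Let $\Theta_0$ be an edge polynomial of $\Theta$. Choose a linear functional $\nu$ on $A$ whose minimum on the polygon is attained exactly along that edge. It grades both $\mathbb Z[A]$ and $\mathbb Z[A]/(\Theta_0)$. Call the edge *rigid* if

1. $\Theta_0\doteq1-w$ or $\Theta_0\doteq[j]_w$, for some $w\in A$ and $j\ge2$; and
2. the image of $\Theta$ in $\mathbb Z[A]/(\Theta_0)$ is nonzero, and its lowest homogeneous component is a unit.

**Lemma 4.1.** *Suppose that the edge is rigid and that $\Theta=GH$ in $\mathbb Z[A]$. Then the lowest component of $G$ or of $H$ is a monomial.*

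*Proof.* Work in $\mathbb Z[L]$ for a sufficiently large lattice $L$. Write $w=w_0^r$ with $w_0$ primitive and $r\ge1$. After multiplying by units, the lowest components $G_0,H_0$ lie in $\mathbb Z[w_0^{\pm1}]$ and have product $\Theta_0$.

Up to a unit, $\Theta_0$ is the product of the $\Phi_d(w_0)$ with $d\mid r$, or of those with $d\mid jr$ and $d\nmid r$. In either index set, every element can be joined to the largest one by successive multiplications by primes, without leaving the set.

Suppose that neither $G_0$ nor $H_0$ is a monomial. Then, for some $d$ and some prime $p$, one of them is divisible by $\Phi_d$ and the other by $\Phi_{dp}$. These two polynomials have a common factor modulo $p$. Hence $(G_0,H_0)$ is a proper ideal, although $G_0$ and $H_0$ have no common factor.

Since $\Theta_0\nmid\Theta$, there is a least degree $q$ such that $G_0\nmid G_q$ or $H_0\nmid H_q$. All components of $\Theta$ of degree less than $q$ are divisible by $\Theta_0$, and
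$$\Theta_q\equiv G_0H_q+H_0G_q\pmod{\Theta_0}.$$
The right side is not divisible by $G_0H_0$, because that would force $G_0\mid G_q$ and $H_0\mid H_q$. So it is the lowest component in condition 2. It lies in the proper ideal $(G_0,H_0)$ and cannot be a unit, a contradiction. $\square$

**Lemma 4.2.** *In types I and II every edge is rigid. In type III the edges parallel to $z$ are rigid.*

*Proof.* In type I, reduction of (4) modulo $[k_3+1]_{y_3}$ gives $y_3^{k_3}[k_1]_{y_1}[k_2]_{y_2}$. Its lowest component is a monomial, since $\nu(y_1)$ and $\nu(y_2)$ are nonzero. The other edges are treated in the same way. Likewise, (5) reduces to $-z^m[a]_x[b]_y$ modulo $[m]_z$, which handles the edges parallel to $z$.

By symmetry, it remains to consider the edge $x^a-z^m$ in type II. Here we may take $\nu(x)=m$ and $\nu(y)=a-m$, and both are positive. Modulo $x^a-z^m$,
$$\begin{aligned}(1-x)(1-y)(1-z)\Theta&\equiv(1-x^a)\bigl((1-x^{a+1})(1-y^{b+1})-(1-y^b)(1-x^{a+1}y)\bigr)\\&=(1-x^a)(1-y)(y^b-x^{a+1}).\end{aligned}$$
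Moreover,
$$\nu(y^b)-\nu(x^{a+1})=ab-m(a+b+1)=n\ne0 .$$
The lowest component is therefore $y^b$ or $-x^{a+1}$. $\square$

**Proposition 4.3.** *In each of the three types, $\Theta=fg$, where $f$ is a planar prime. In types I and II one has $g=1$. In type III, the support of $g$ lies on the line through $u=x^ay^{-b}$, and the polygon of $f$ is a parallelogram with sides parallel to $u$ and $z$. Its edge polynomial in the direction $z$ is $[m]_z$.*

*Proof.* Factor $\Theta$ in $\mathbb Q[L]$, where $L$ is any lattice containing its support. By Gauss's lemma, we may take the factors in $\mathbb Z[L]$. Newton polygons add under multiplication, and Lemma 4.1 shows that each rigid edge comes from a single irreducible factor. That factor is not supported on a line, since it would then equal the edge polynomial, which does not divide $\Theta$.

In types I and II, every irreducible factor therefore accounts for at least three of the at most six edges. If $\Theta$ is reducible, then $\Theta=GH$ with two irreducible factors whose polygons are triangles. A triangle is not centrally symmetric, so $H\doteq\bar G$. The constant coefficient of $G\bar G$ is the sum of the squares of the coefficients of $G$, and so is at least $3$. This contradicts Lemma 3.3.

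In type III, a Minkowski summand of the parallelogram that has one edge parallel to $z$ also has the opposite edge. So exactly one irreducible factor $f$ has such edges. The other factors are supported on lines parallel to $u$. Their product $g$ is the greatest common divisor of the restrictions of $\Theta$ to all lines parallel to $u$, and it does not change when $L$ is enlarged. Hence $f$ is irreducible in $\mathbb Q[A]$. It is symmetric by uniqueness. $\square$

## 5. Recovering the knot

By Proposition 4.3, if $K$ or $-K$ has type I, II or III, then $\delta(K)$ contains exactly one orbit of planar primes. We first describe $\delta(K)$ for the remaining knots.

Suppose that some parameter is $\pm1$, say $p_1$. Put $a=(p_1+p_2)/2$ and $b=(p_1+p_3)/2$, so that $n=ab$. Then $K$ is the two-bridge knot $K(a,b)$ bounding the plumbing of two unknotted annuli with $a$ and $b$ full twists. As an oriented knot it depends only on the unordered pair $\{a,b\}$, and $-K(a,b)=K(-a,-b)$.

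**Lemma 5.1.** *For $ab\ne0$, the set $\delta(K(a,b))$ consists of orbits of binomials $v-1$. The values of $Q(v)/2n$ on these orbits are $a$ and $1/a$ if $|a|\ge2$, together with $b$ and $1/b$ if $|b|\ge2$.*

*For $P(5,5,-3)$ one has $n=-1$, and $\delta$ is a nonempty set of orbits of binomials $v-1$ with $Q(v)<0$.*

*Proof.* For $K(a,b)$, formula (4) gives
$$\Theta\doteq\frac{(y_2^a-1)(y_3^b-1)}{(y_2-1)(y_3-1)}.$$
By (3), the values of $Q/2n$ on $y_2^a,y_2,y_3^b,y_3$ are $a,1/a,b,1/b$. The binomials in $y_2$ cancel if $|a|=1$, and those in $y_3$ cancel if $|b|=1$.

Any other cancellation within an orbit requires $a=b$, $|a|\ge2$, and $y_3=(t^jy_2)^{\pm1}$ for some $j$. Pairing this equation with $y_2$, using the bilinear form of $Q$, gives $\operatorname{tr}t^j=\pm1/a$. But $\operatorname{tr}t=2-1/a^2$, so the denominator of $\operatorname{tr}t^j$ is exactly $a^{2|j|}$. This is impossible.

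For $P(5,5,-3)$, put $w=x/y$. Then (6) gives
$$\Theta=x^2-xy+y^2\doteq\frac{(w^6-1)(w-1)}{(w^3-1)(w^2-1)}.$$
Since $Q(w)=-2$, the four binomials lie in distinct admissible orbits. $\square$

*Proof of Theorem 2.5.* The first assertion follows from Proposition 4.3 and Lemma 5.1, because the knots $K(a,b)$ with $|a|=|b|=1$ are the trefoils and the figure-eight knot. Now let $h$ be as in the theorem. By Lemma 3.1, $n=n'$ and $Q'\circ h=-Q$.

Suppose first that $\delta(K)$ contains no planar primes. The same is then true of $\delta(K')$. If $n=-1$, both knots are $\pm P(5,5,-3)$, and the sign of $Q$ gives $K'=-K$. Otherwise $K=K(a,b)$ and $K'=K(a',b')$, with $|a|\ge2$, say. Lemma 5.1 shows that $-a\in\{a',b'\}$. Since $ab=a'b'$, we get $\{a',b'\}=\{-a,-b\}$, so $K'=-K$.

Suppose from now on that $\delta(K)$ contains a planar prime. After composing $h$ with a power of $t$, we have $h(f)\doteq f'$. By Lemma 3.1, it suffices to show that $h$ matches the $y_i$ with the $y_i'$, up to order and inversion.

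For this purpose we may replace either knot by its inverse, interchange the labels $x'$ and $y'$, and compose $h$ with inversion. We may thus assume that both knots have type I, II or III, that $Q'\circ h=\pm Q$, and that $h$ has determinant $\pm1$ in the bases $(y_1,y_2)$ and $(y_1',y_2')$.

The two types agree. Indeed, type II is the only one in which some edge polynomial of $f$ has augmentation zero. The polygon of $f$ is a hexagon in type I and a parallelogram in type III.

*Type I.* The edge polynomial $[k_i+1]_{y_i}$ determines $y_i$ up to inversion, which is what we need.

*Type II.* The vertex $z^m$ and its opposite can be recognized from $f$. If $m\ge2$, the polygon is a hexagon, and these are the vertices at which two edges of augmentation zero meet. If $m=1$, the polygon is a parallelogram. By (6), there are then two positive terms and $(a-1)(b-1)=n+2\ge3$ negative terms. The vertices in question are those whose coefficients have the more frequent sign.

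The edge vectors leaving $z^m$ are $u_1=x^az^{-m}$ and $u_2=y^bz^{-m}$. We may therefore assume that $h(u_i)=u_i'$. By (3),
$$Q(u_1)=2n(a-m),\qquad Q(u_2)=2n(b-m),\qquad\det(u_1,u_2)=n+m.$$
The numbers $a-m$, $b-m$ and $n+m=ab-m(a+b)$ are positive. Hence $(a,b,m)=(a',b',m')$, and so $h(x)=x'$ and $h(y)=y'$.

*Type III.* For $u=x^ay^{-b}$, formula (3) gives
$$Q(z)=2(a+b+1)>0,\qquad Q(u)=-2(a+b)\bigl(m(a+b)-ab\bigr)-2ab<0.\tag{7}$$
The bilinear form of $Q$ takes the value $a-b$ on $(u,z)$, and $\det(u,z)=a+b$.

Suppose that $h(z)$ is parallel to $z'$. Comparing edge polynomials gives $m=m'$, and we may assume that $h(z)=z'$. Then (7) gives $a+b=a'+b'$, and $n=n'$ gives $ab=a'b'$. After relabeling, $a=a'$ and $b=b'$, so (7) gives $h(u)=(u')^{\pm1}$. The exponent $-1$ forces $a-b=0$, and interchanging $x'$ and $y'$ then changes it to $+1$. Thus $h(x)=x'$ and $h(y)=y'$.

It remains to exclude the case in which $h(z)$ is parallel to $u'$ and $h(u)$ is parallel to $z'$. Put $w=h^{-1}(z')$. The edge polynomial of $f$ in the direction $u$ is $[m']_w$. It divides $x^a+y^b$ or $x^a-z^m+y^b$ in $\mathbb Z[A]$, and these have augmentations $2$ and $1$. Hence $m'=2$ and $ab<m(a+b)$, and $1+w$ divides $1+u$. So $u=w^{\pm k}$ with $k$ odd and positive. Symmetrically, $m=2$.

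If $k>1$, then $g\doteq(1+u)/(1+w)$ contributes the orbit of $u^2-1$ to $\delta(K)$. Its image under $h$ is an orbit of binomials on which $Q'$ is positive. However, every orbit of binomials in $\delta(K')$ comes from $g'$, and so has $Q'$ negative by (7). Therefore $k=1$.

Thus $h(u)=(z')^{\pm1}$, and symmetrically $h(z)=(u')^{\pm1}$. Comparing determinants gives $a+b=a'+b'$. The equation $Q'(z')=-Q(u)$ now reads
$$(a+b)\bigl(2(a+b)-ab-1\bigr)+(ab-1)=0.$$
Both summands are nonnegative, so $a=b=1$. The first summand is then $4$, a contradiction. $\square$

*Proof of Theorem 1.1.* Suppose that the sum is rationally slice. If some $\delta(K_i)$ is nonempty, then Proposition 2.1 and Theorem 2.5 give $K_j=-K_i$ for some $j$, contrary to the hypothesis.

So every $K_i$ is a trefoil or the figure-eight knot. The hypothesis then makes all the $K_i$ equal to the same trefoil. By (3), the form $v\mapsto\omega(v,tv)$ is definite on $\bigoplus A_\alpha$. It vanishes on the nonzero $t$-invariant Lagrangian $\Lambda$, which is impossible. $\square$

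### Consequences

For *Corollary 1.2*, let $K$ be a non-ribbon classical pretzel knot with $n\neq0$ and $K=-K$. If $\delta(K)=\varnothing$, then $K$ is the figure-eight knot $E_1$. Otherwise apply Proposition 2.1 to $K\mathbin\#K$. A triple of odd integers is never a permutation of its negative, so the proof of Theorem 2.5 shows that $K=K(a,-a)=E_a$ for some $a$.

Each $E_a$ equals $-E_a$ and is smoothly rationally slice [Cha07]. Theorem 1.1 therefore gives the statement about $\mathcal C_{\mathbb Q}$. The polynomials $a^2t^2-(2a^2+1)t+a^2$ of the $E_a$ are distinct and irreducible. By the classical Fox–Milnor condition [FM66], these knots are independent elements of order two in $\mathcal C$.

The first assertion of *Corollary 1.3* follows at once. For the second, we must rule out nontrivial knots with $n=0$. Such a knot has every $|p_i|\ge3$, and we may assume that $p_1,p_2>0>p_3$. The equation
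$$(p_1+p_3)(p_2+p_3)=p_3^2-1$$
forces both factors to be positive. Up to mirroring, $F$ is then quasipositive [Rud93], so the Ozsváth–Szabó $\tau$-invariant is $\pm1$ [Liv04]. This invariant vanishes for smoothly rationally slice knots [OS03, Theorem 1.1].

For *Corollary 1.4*, Corollary 1.2 shows that the non-ribbon summands of a slice sum can be grouped into pairs $K\mathbin\#-K$. Each such pair is ribbon.

Finally, consider a knot $K$ as in *Corollary 1.5*. It is not ribbon [GJ11], it is not any $E_a$, and it differs from its reverse $K^r$ [Tro63]. If $n\ne0$, Theorem 1.1 applies to $K\mathbin\#-K^r$. If $n=0$, both $K$ and $K^r$ are slice.
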